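# Pinching and plumbing without geometric finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cui and Tan proved that simple pinching paths of geometrically finite rational maps converge, and that every geometrically finite map with parabolic cycles is the limit of such a path. We prove both theorems for arbitrary rational maps, assuming only that the cycles involved are backward stable. We show that this assumption always holds for polynomials without irrationally indifferent cycles. This proves the Goldberg–Milnor conjecture for all such polynomials, with no condition on critical orbits, renormalization or connectivity.

## 1. Introduction

### Previous results

Goldberg and Milnor [GM] conjectured that every polynomial with a parabolic cycle has a small perturbation that turns the immediate basin of the cycle into attracting basins and preserves the topological dynamics on the Julia set. The best results I know on this conjecture, and on the inverse operation of pinching, are the following.

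- Cui and Tan [CT, Theorems 1.3 and 1.4] proved the convergence of simple pinching, and its converse (simple plumbing), for **geometrically finite** rational maps. This gives the conjecture for those maps. See also Haïssinsky [H2] and Kawahira [Ka].
- Gao, Gao and Peng proved the rational analogue of the conjecture for Cantor Julia sets [GGP1] and for "simple parabolic maps", whose nontrivial Julia components are Jordan curves [GGP2].
- Convergence of simple pinching was extended to semi-hyperbolic polynomials [H3] and to weakly hyperbolic maps [HT]. Both hypotheses impose degree bounds throughout the Julia set.
- Haïssinsky's parabolic surgery [H1] makes a repelling point parabolic when that point is outside the postcritical set.

### Definitions

All rational maps have degree $d\ge2$. A *pullback of order $n\ge0$* of a domain $D$ is a component of $f^{-n}(D)$. Throughout, $Y$ is a finite nonempty union of repelling or parabolic cycles, and $Y'=f^{-1}(Y)\setminus Y$.

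**Definition.** $Y$ is *backward stable* if for every $\varepsilon>0$ there is $\delta>0$ such that all pullbacks of the discs $D(y',\delta)$, $y'\in Y'$, have spherical diameter less than $\varepsilon$.

No bound on the degrees of these pullbacks is assumed.

We recall simple pinching from [CT, §5]. Take some attracting, non-superattracting cycles of $f$ on which no critical orbit lands. In the quotient torus of each, choose an annulus $A$ that misses the projections of the critical orbits. The lifts of $A$ to the basin are *bands*, and the lifts of its equator are *core arcs*. We require that exactly one core arc ends at each point of the cycle, and that its other end is a repelling periodic point, called a *repelling end*. A *star* is the union of all closed core arcs with a given endpoint in $J(f)$.

Identify $A$ conformally with $(\mathbb R/\mathbb Z)\times(-a,a)$ and stretch the second coordinate $y$ by the density
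$$m_t(y)=\min\{e^{2t},\max\{1,a/(2|y|)\}\},\qquad t\ge0 .$$
Lift the resulting Beltrami coefficient to the bands, extend it by zero, and let $\phi_t$ integrate it. The maps $f_t=\phi_tf\phi_t^{-1}$ form a *simple pinching path*.

### New results

**Theorem A (pinching).** Let $f_t=\phi_tf\phi_t^{-1}$ be a simple pinching path of any rational map, with $\phi_t$ fixing three points of $J(f)$. Suppose the set $Y$ of repelling ends is backward stable. Then $f_t$ converges uniformly to a rational map $g$, and $\phi_t$ converges uniformly to a map $\phi$ with $\phi f=g\phi$. The nontrivial fibres of $\phi$ are exactly the stars, $\phi:J(f)\to J(g)$ is a homeomorphism, and $\phi(Y)$ consists of parabolic cycles.

**Theorem B (plumbing).** Let $g$ be any rational map and $Y$ a backward stable union of parabolic cycles. There are a rational map $f$ of the same degree and a homeomorphism $\varphi$ of the sphere, arbitrarily uniformly close to $g$ and to the identity, such that:

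1. $\varphi(J(g))=J(f)$, and $\varphi g=f\varphi$ outside the immediate basin of $Y$, in particular on $J(g)$;
2. $\varphi$ maps the immediate basin of $Y$ onto a union of immediate attracting basins, and $\varphi(Y)$ is repelling;
3. $g$ is the limit of a suitably normalized simple pinching path of $f$.

If $g$ is a polynomial, $f$ can be taken to be a polynomial.

**Theorem C.** $Y$ is backward stable in each of these cases:

1. $Y$ misses the $\omega$-limit set of every recurrent critical point;
2. the Julia set is totally disconnected;
3. the map is a polynomial, and no component of its filled Julia set that meets $Y$ contains an irrationally indifferent periodic point.

**Corollary.** For every polynomial without irrationally indifferent cycles, the Goldberg–Milnor conjecture holds and every simple pinching path converges.

Geometrically finite maps satisfy C(1), so Theorems A and B contain [CT, Theorems 1.3 and 1.4]. Case C(1) also allows Cremer points, Siegel discs and Herman rings. The Corollary allows infinitely renormalizable maps, Julia sets that have positive area or are not locally connected, and recurrent critical orbits that accumulate on $Y$.

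I do not prove the full conjecture. The case left open is when C(1) and C(3) both fail. I also do not treat the non-simple pinchings of [CT].

The main step is an area estimate, Lemma 5, that survives changes of conformal structure. The use of David maps follows [H1], and the local cut-and-glue surgery is that of [CT].

## 2. Tools

A homeomorphism of $\mathbb C$ is *principal* if it is conformal near $\infty$ and equals $z+O(1/z)$ there. A *David map* is an orientation-preserving homeomorphism $\psi\in W^{1,1}_{\rm loc}$ whose dilatation satisfies
$$\operatorname{area}\{K_\psi>s\}\le Ce^{-cs}\qquad(s\ge1).\tag{1}$$
Since $|D\psi|^2=K_\psi\operatorname{Jac}\psi$, a principal homeomorphism that satisfies (1) and is locally quasiconformal off a finite set is a David map. We use two known facts.

**(D1)** [D] David maps and their inverses preserve null sets. A principal David map is determined by its Beltrami coefficient.

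**(D2)** [T] Let $\psi_n$ be principal David maps, conformal outside a fixed disc, with the same constants in (1). Then a subsequence converges uniformly to a principal David map. If the coefficients converge in measure to $\nu$, the whole sequence converges and the limit has coefficient $\nu$.

The last sentence follows from the previous one and (D1): the $\psi_n$ are bounded in $W^{1,3/2}_{\rm loc}$, so the Beltrami equation passes to the limit.

For a connected set $S\Subset O$, with $O$ simply connected, $\operatorname{mod}(O,S)$ is the modulus of the annulus between $\partial O$ and the filled closure of $S$.

**Lemma 1.** Let $\pi:O\to O'$ be a proper holomorphic map of degree at most $N$ between bounded simply connected domains. Let $S'\Subset O'$ be a domain and $S$ a component of $\pi^{-1}(S')$.

(a) Suppose $S'$ has hyperbolic diameter at most $R$ in $O'$ and contains a hyperbolic ball $E$ of radius $r$. Then $S\cap\pi^{-1}(E)$ contains a round disc of radius $c(N,R,r)\operatorname{diam}S$.

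(b) If $\operatorname{mod}(O',S')\ge m$, then $\operatorname{mod}(O,S)\ge m/N^2$ and
$$\operatorname{area}\pi^{-1}(S')\le(1+4\pi m/N^2)^{-1}\operatorname{area}O .$$

*Proof.* (a) The hyperbolic diameter of $S$ is bounded in terms of $N$ and $R$ [CJY, §2]. Apply the Schwarz lemma at a preimage in $S$ of the centre of $E$, and then the Koebe theorem.

(b) Cut the annulus into $N$ concentric annuli of equal modulus. One of them contains no critical value. Its preimages are annuli of modulus at least $m/N^2$, which bound disjoint discs and together surround $\pi^{-1}(S')$. Apply McMullen's area inequality [Mi, Appendix B] to each. ∎

**Lemma 2.** Suppose a homeomorphism conjugates $f|J(f)$ to the restriction of a rational map $g$ to a completely invariant set $X$. Then $X=J(g)$.

*Proof.* Montel's theorem gives $J(g)\subset X$. Every nonempty relatively open subset of $X$ has an iterate equal to $X$, so the iterates of $g$ are equicontinuous at no point of $X$. ∎

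## 3. Nests and the area estimate

In this section $\infty$ lies in the Fatou set of $f$. The set $Y'\subset J(f)$ contains no periodic point. Sullivan's theorem and the classification of Fatou components therefore give:

**(O)** The closure of the forward orbit of a compact subset of the Fatou set misses $Y'$.

A *limit continuum* is a Hausdorff limit of closures of pullbacks of discs $D(y',\delta_k)$, with $y'\in Y'$ and $\delta_k\to0$. By (O), limit continua lie in $J(f)$. Backward stability says exactly that they are all points.

Put
$$U=D(Y',\delta),\qquad \Omega=\bigcup_{n\ge0}f^{-n}(U).$$
We always take $\delta$ so small that the discs of $U$ are disjoint and away from $Y$, that $\Omega$ is bounded, and that $U$ misses every critical orbit whose closure misses $Y'$.

**Lemma 3.** Suppose no nondegenerate limit continuum meets $Y$. For small $\delta$, the diameter of a component of $\Omega$ tends to $0$ as its distance to $Y$ tends to $0$. If $Y$ is backward stable, the components of $\Omega$ become uniformly small as $\delta\to0$.

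*Proof.* Fix a small $\varepsilon_0$. By hypothesis, for all small $\delta_0$, every pullback of a disc $D(y',\delta_0)$ that meets $D(Y,\delta_0)$ lies in $D(Y,\varepsilon_0)$. In this proof, "pullback" refers to these $\delta_0$-discs.

Let $X$ be a Hausdorff limit of pullbacks $X_k$ with $\operatorname{dist}(X_k,Y)\to0$. For fixed $j$ and large $k$, $f^j(X_k)$ is a pullback meeting $D(Y,\delta_0)$. So the orbit of $X$ stays in $\overline{D(Y,\varepsilon_0)}$. By the local dynamics at $Y$, a point of $X\setminus Y$ would be attracted to a parabolic cycle. It would have a neighbourhood whose orbit stays in $D(Y,2\varepsilon_0)$, and such a neighbourhood meets no pullback. Hence $X$ is a point.

Thus pullbacks near $Y$ are small, and so are pullbacks of positive order near $Y'$. Choose $\delta<\delta_0/2$ so that pullbacks of positive order meeting $U$ have diameter less than $\delta_0/2$.

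We now follow Rivera-Letelier's construction of nice sets [R]. Put $U_n=\bigcup_{j\le n}f^{-j}(U)$. We claim that each component of $U_n$ meeting $U$ lies in a $\delta_0$-disc. This is clear for $n=0$. Let $X$ be a component of $f^{-1}(U_{n-1})$, and let $j\ge1$ be minimal with $f^j(X)\cap U\ne\emptyset$. Then $f^j(X)\subset U_{n-j}$, so by induction $X$ lies in a pullback of order $j$. If $X$ meets $U$, it therefore has diameter less than $\delta_0/2$. Since $U_n=U\cup f^{-1}(U_{n-1})$, the claim follows.

The claim passes to the increasing union $\Omega$. Iterating any component of $\Omega$ until it first meets $U$ shows that it lies in a pullback. Both assertions follow, since $\delta_0$ was arbitrarily small. ∎

From now on we assume that **pullbacks of simply connected subdomains of $U$ are simply connected**. This is automatic for polynomials. It also holds if $Y$ is backward stable and $\delta$ is small, because all pullbacks are then small.

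For a Jordan domain $B\ni y$, let $B^*$ be obtained by adding all components of $\Omega$ that meet $B$ and filling the holes. Then $B^*$ is a simply connected domain and $\partial B^*\cap\Omega=\emptyset$.

In each $D(y',\delta/2)$ fix a closed round disc $E_{y'}$ in the Fatou set. Fix $\eta>0$ smaller than $\delta/8$ and than half the radii of these discs.

A *nest* is a sequence $B_k=\bigcup_{y\in Y}B_k(y)$, $k\ge0$, where the $B_k(y)$ are simply connected neighbourhoods of $y$ with
$$B_{k+1}(y)\Subset B_k(y),\qquad\partial B_k\cap\Omega=\emptyset .$$
Let $V_k$ be the union of the components of $f^{-1}(B_k)$ meeting $Y'$. We require $B_0$ to be so small that the components of $f^{-1}(B_0)$ are simply connected and contain one point of $f^{-1}(Y)$ each, that $V_0\subset D(Y',\delta/2)$, and that $V_0$ misses the orbits of the $E_{y'}$. The last condition is possible by (O).

Let $\Omega_k^n$ be the set of points that enter $V_k$ at some time in $[0,n)$, and put $\Omega_k=\Omega_k^\infty$. Since $f(\partial V_k)\subset\partial B_k$,
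$$\text{pullbacks of positive order of subdomains of }U\text{ miss every }\partial V_k.\tag{2}$$
This is a version of the nice couples of [PR].

**Lemma 4.** (a) On each component $W$ of $\Omega_k$, the first entry time $m$ to $V_k$ is constant. The map $f^m$ sends $W$ properly onto a component of $V_k$, with degree at most $N=d^{2d-2}$.

(b) There is $N_k$, depending only on $f$ and $V_k$, with the following property. Let $j\ge1$ be the first positive time with $f^j(x)\in V_k$, and let $X\ni x$ be the corresponding pullback of a disc of $U$. Then $f^j|X$ has degree at most $N_k$, and $f^i(X)\cap V_k=\emptyset$ for $0<i<j$.

*Proof.* (a) Pull a component of $V_k$ back along an orbit that ends with its first entry. By (2), the pullbacks of positive order miss $V_k$. So the entry time is constant on each of them, and they are distinct components of $\Omega_k$. Each critical point lies in at most one of them.

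(b) The disjointness follows from (2). Suppose $f^i(X)$, $0<i<j$, contains a critical point $c$. The orbit of $c$ meets $U$, so it enters $V_k$ at some first time $m_c$. Disjointness forces $i+m_c\ge j$. Hence the degree is at most $d^{1+\max_cm_c}$. ∎

**Lemma 5 (area estimate).** Given $\kappa>0$, there is $\lambda<1$, depending only on $\kappa,f,\delta,B_0$ and the discs $E_{y'}$, with the following property. Let $0\le n\le\infty$, and let $\chi_0,\chi_1,\dots$ be homeomorphisms of $\mathbb C$ such that:

- $\chi_{l+1}f\chi_l^{-1}$ is holomorphic on $\chi_l(\Omega)$ for $l\ge0$;
- $|\chi_l-\mathrm{id}|\le\eta$ for $l\ge1$;
- $\operatorname{mod}(\chi_lB_k(y),\chi_lB_{k+1}(y))\ge\kappa$ for $1\le l\le n$ and all $k,y$.

Then $\operatorname{area}\chi_0(\Omega^n_k)\le\lambda^k\operatorname{area}\chi_0(\Omega)$ for all $k$.

Note that $\chi_0$ is not assumed close to the identity.

*Proof.* Write $|X|=\operatorname{area}\chi_0(X)$. Let $W$ be a component of $\Omega_k$ with entry time $m<n$. Split it into
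$$W_1=W\cap f^{-m}(V_{k+1}),\qquad W_2=(W\cap\Omega_{k+1})\setminus W_1,\qquad W_3=W\setminus\Omega_{k+1}.$$
Lemma 1(b), applied to $\chi_{m+1}f^{m+1}\chi_0^{-1}$, gives $|W_1|\le\lambda_1|W|$ with a uniform $\lambda_1<1$.

Let $z\in W_2$ and $x=f^m(z)$. The point $x$ returns to $V_0$. Take $j$ and $X$ from Lemma 4(b) for $V_0$, with $f^j(X)=D(y',\delta)$. By (2), $X\subset V_k\setminus V_{k+1}$. Let $\widetilde X\subset W$ be the pullback of $X$ of order $m$ containing $z$. Then
$$f^{m+j}:\widetilde X\to D(y',\delta)\quad\text{has degree at most }NN_0.\tag{3}$$
A point of $\widetilde X$ that this map sends into $E_{y'}$ never visits $V_{k+1}$. Indeed, it is outside $V_k$ before time $m$, in $X$ at time $m$, and outside $V_0$ afterwards. So it lies in $W_3$.

Apply Lemma 1(a) to $\chi_{m+j}f^{m+j}\chi_0^{-1}$ with $S'=\chi_{m+j}(D(y',\delta/2))$. The constants are uniform by the choice of $\eta$. We obtain a round disc centred at $\chi_0(z)$, a definite fraction of whose area lies in $\chi_0(W_3)$. The $5r$-covering lemma now gives $|W_2|\le C|W_3|$.

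Hence $(1-\lambda_1)|W|\le(C+1)|W_3|$, so $|W\cap\Omega_{k+1}|\le\lambda|W|$ with a uniform $\lambda<1$. Summing over $W$ gives $|\Omega^n_{k+1}|\le\lambda|\Omega^n_k|$. ∎

## 4. The local model

Write $\|w\|=\max(|\operatorname{Re}w|,|\operatorname{Im}w|)$ and
$$\Pi=\{|\operatorname{Im}w|\le\tfrac12,\ \operatorname{Re}w\le\tfrac12\}.$$
For $T\ge1$ let $\mathcal S_T=(\mathbb C/2iT\mathbb Z)\cup\{+\infty\}$. This is a plane with coordinate $e^{-\pi w/T}$, compactified by the point $-\infty$. We represent its points with $|\operatorname{Im}w|\le T$.

Define a homeomorphism $h:\mathcal S_1\to\mathbb C$ as follows. For $x\ge1$, let $s\in[-4x,4x]$ be arclength on the square $\|w\|=x$, measured clockwise from $-x$. The coordinates $(x,s)$ are locally bi-Lipschitz with a uniform constant. Let $h(-x+iy)$ be the point $(x,s)$, where $s$ is odd in $y$ and
$$s=y\quad(0\le y\le\tfrac12),\qquad s=\tfrac12+(8x-1)(y-\tfrac12)\quad(\tfrac12\le y\le1).$$
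Extend $h$ to a bi-Lipschitz map from the remaining compact disc onto $\{\|w\|\le1\}$, so that $h$ is the identity on $\Pi$. Then $K_h\le C(1+\|h\|)$.

Put $H_T(w)=Th(w/T)$. This maps $\mathcal S_T$ onto $\mathbb C$, is the identity on $T\Pi$, and satisfies
$$K_{H_T}\le C(1+\|H_T\|/T).\tag{4}$$
The map $h_T=H_T^{-1}h:\mathcal S_1\to\mathcal S_T$ is the identity on $\Pi$. On any compact set it equals $h$ for large $T$. Moreover, uniformly in $T$,
$$K_{h_T}\le C(1+\|h\|).\tag{5}$$
Where $\|h\|\le T$, this follows from (4). Elsewhere $h_T(-x+iy)=-x+iy'$ with $x\ge T$, and for $y\ge0$ the value $y'$ is one of
$$y,\qquad \tfrac12+(8x-1)(y-\tfrac12),\qquad T-\frac{T(8x-1)(1-y)}{8x-T}.$$
In each case $1\le\partial_yy'\le8x$ and $|\partial_xy'|\le4$. This proves (5).

Regard $\{|\operatorname{Im}w|>\frac14\}\subset\mathcal S_1$ as a band with core line $|\operatorname{Im}w|=1$, so that $a=3/4$. Its pinching is
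$$p_t:\mathcal S_1\to\mathcal S_{T(t)},\qquad p_t(x+iy)=x+i\int_0^ym_t(1-|r|)\,dr,$$
where $T(t)=\int_0^1m_t\to\infty$. On each compact subset of the strip $\{|\operatorname{Im}w|<1\}$, the map $p_t$ eventually equals a homeomorphism $p_\infty$ from this strip onto $\mathbb C$.

The homeomorphisms $\theta_t=h_{T(t)}^{-1}p_t=h^{-1}H_{T(t)}p_t$ are the identity on $\Pi$. They converge uniformly on $\mathcal S_1\cup\{-\infty\}$ to the map $\theta$ that equals $h^{-1}p_\infty$ on the strip and sends the closed core line to $-\infty$. Indeed, given $R$, for large $t$ the homeomorphism $H_{T(t)}p_t$ equals $p_\infty$ on $p_\infty^{-1}\{\|w\|\le R\}$. It therefore maps the complement of this set into $\{\|w\|>R\}$.

## 5. Proof of Theorem A

**Charts.** Put $\mathcal D=\mathcal S_1\setminus\Pi$ and $\Sigma=\{|\operatorname{Im}w|>\frac12\}\subset\mathcal D$.

Consider one of the attracting cycles, of period $q$. Choose $\tau>0$ so that $A$ is conformally $\{|\operatorname{Im}w|>\frac14\}/\tau\mathbb Z$, with the dynamics moving to the right. Extend this identification from a neighbourhood of $\overline\Sigma/\tau\mathbb Z$ to a diffeomorphism of tori. The equator has intersection number $\pm1$ with a loop around the attracting point. So, after Dehn twists in the complementary annulus, the period $2i$ corresponds to that loop.

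Lift the diffeomorphism near $+\infty$ by the linearizing coordinate, and along $\overline\Sigma$ by the conformal parametrization of the band. After precomposing with a large translation, we get a quasiconformal map $\iota$, defined near $\overline\Sigma\cup\{\operatorname{Re}w\ge-\tau\}\cup\{+\infty\}$, with $f^q\iota(w)=\iota(w+\tau)$. It is injective near $+\infty$, and hence everywhere by this equation. Put $\iota_j(w)=f^j\iota(w-j\tau/q)$ for $0\le j<q$.

Let $\mathbf D$ be the union of the disjoint domains $\iota_j(\mathcal D)$, over all the chosen cycles. Then $f(\mathbf D)\subset\mathbf D$. Let $\mathbf D'$ be the union of the components of $f^{-1}(\mathbf D)$ that miss $\mathbf D$. If the translation is large, $\mathbf D$ consists of sub-bands and arbitrarily small discs about the attracting points. So we may assume:
$$\overline{\mathbf D}\setminus Y\text{ contains no critical value, and }\overline{\mathbf D'}\setminus Y'\text{ misses the critical orbits.}\tag{6}$$

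Call the components of $\mathbf D$ and of the sets $f^{-n}(\mathbf D')$, $n\ge0$, *pieces*. They are disjoint, and the coefficient of $\phi_t$ vanishes outside them. By (6), each piece $\Delta$ has a chart $\iota_\Delta:\mathcal D\to\Delta$, obtained from some $\iota_j$ by a univalent inverse branch.

Points of $\overline\Sigma$ are at bounded hyperbolic distance from the core line in the band. Linearization at $Y$ therefore gives
$$\operatorname{dist}(\iota_j(w),Y)\le Ce^{c\operatorname{Re}w}\qquad(w\in\overline{\mathcal D},\ \operatorname{Re}w\le0).\tag{7}$$

The diameters of the pieces tend to $0$. To see this, split a component of $\mathbf D'$ into a short tail at $Y'$ and a remainder. All pullbacks of the tail are small by backward stability. The remainder is compactly contained in a simply connected domain in the basin that misses the postcritical set, so its pullbacks shrink by the Shrinking Lemma [CT, §2.4].

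Place $\infty$ at $\iota_0(1/4)$, which has a neighbourhood missing all pieces, and take $\phi_t$ principal. This change of normalization is harmless, because the limit will be injective on $J(f)$.

**Factorization.** Let $\Theta_t=\iota_\Delta\theta_t\iota_\Delta^{-1}$ on each piece, and $\Theta_t=\mathrm{id}$ elsewhere. Since the pieces shrink, $\Theta_t$ is a homeomorphism and converges uniformly to a map $\Theta$. This map is the identity on $J(f)$, and its nontrivial fibres are the stars.

Put $\psi_t=\phi_t\Theta_t^{-1}$. On a piece,
$$\psi_t=(\phi_t\iota_\Delta p_t^{-1})\circ h_{T(t)}\circ\iota_\Delta^{-1}.$$
The first factor is conformal on $p_t(\Sigma)$. Elsewhere $p_t$ is the identity, and this factor has the coefficient of $\iota_j$. Let $\nu_t$ be the coefficient of $\psi_t$ on the pieces, extended by zero. By §4, $\nu_t$ converges almost everywhere to some $\nu$, and its dilatation at $\iota_\Delta(w)$ is at most $C(1+\|h(w)\|)$.

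**The David condition.** Take linearizing discs $B$ at the points of $Y$. By Lemma 3, for small $\delta$ the sets $B^*$ lie in slightly larger linearizing discs. Pulling them back by the local branches of $f^{-(k+k_0)L}$, for suitable fixed $L$ and $k_0$, gives a nest with constant moduli. Lemma 5, with every $\chi_l=\mathrm{id}$, gives
$$\operatorname{area}(B_k\cup\Omega_k)\le Ce^{-ck}.$$
By (7), $\iota_\Delta(w)\in B_k\cup\Omega_k$ whenever $\|h(w)\|\ge C'(k+1)$. So the coefficients $\nu_t$ satisfy (1), uniformly in $t$.

For fixed $t$, use $\Theta_t$ on only finitely many pieces and the identity on the others. The corresponding approximations to $\psi_t$ are locally quasiconformal off finite sets and satisfy (1) with common constants. They converge uniformly to $\psi_t$, and their coefficients converge to $\nu_t$. By (D2), $\psi_t$ is the principal David map with coefficient $\nu_t$.

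By (D2) again, $\psi_t$ converges uniformly to the principal David map $\psi$ with coefficient $\nu$. Thus $\phi_t\to\phi=\psi\Theta$ uniformly.

**The limit.** Since $f$ maps stars into stars, there is a continuous $g$ with $g\phi=\phi f$. Both $f_t\phi_t$ and $g\phi_t$ converge uniformly to $g\phi$. Hence $f_t\to g$ uniformly, and $g$ is rational of degree $d$.

The union of $J(f)$ and the stars is completely invariant, so Lemma 2 gives $\phi(J(f))=J(g)$. The open set $\psi(\mathbf D)$ is forward invariant under $g$, and its orbits converge to the cycles of $\phi(Y)\subset J(g)$. These cycles are therefore parabolic. ∎

**Remark 6.** If the charts $\iota_j$ are conformal, then $\nu$ is the coefficient of $h\iota_\Delta^{-1}$ on each piece and is zero elsewhere. In all cases $g\psi=\psi f$ on $J(f)$.

## 6. Proof of Theorem B

We apply §3 to $g$. Constants are independent of the large parameter $T$.

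### Step 1. Coordinates and surgery

We use standard properties of Fatou coordinates; see [Mi, §10]. In a suitable coordinate $z$ at $y\in Y$, an iterate $g^L$ acts on $az^{-p}+b\log z$ as translation by $L$, with a summable error $O(|z|^{p+1})$. Put
$$\zeta=az^{-p}+b\log|z|,\qquad u=\|\zeta\|.$$
Near $y$, the function $u$ is strictly monotone along rays. So $\{u>s\}\cup\{y\}$ is a Jordan domain for large $s$.

For a large constant $M$ there are disjoint attracting petals, one for each attracting direction at $Y$, each mapped onto $\mathbb C\setminus2M\Pi$ by a Fatou coordinate $w$. Let $\mathcal P$ be their union. Likewise there are repelling petals, with coordinates $v$ onto $-(\mathbb C\setminus2M\Pi)$. Normalize along the cycles of petals so that $wg=w+1$ and $vg=v+1$. The differences $w-\zeta$ and $v-\zeta$ are bounded independently of $M$.

In the repelling petals define, for $j\ge0$,
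$$Q_j=\{|\operatorname{Im}v|\le3M,\ |\operatorname{Re}v+2M+j|\le2\},$$
$$Q_j^0=\{|\operatorname{Im}v|\le2M,\ |\operatorname{Re}v+2M+j|\le1\}.$$
Then $g^j:Q_j\to Q_0$ is univalent and $u=j+O(1)$ on $Q_j$. For $M$ large, we also have:

**(P)** Every point of a small punctured neighbourhood of $Y$ lies in some $Q_j^0$ with $j\ge1$, or lies in $\mathcal P$ at $w$-distance at least $1$ from its boundary.

Place $\infty$ at a point of $\mathcal P$ where $w$ is large and positive, away from all $Q_j$.

For large $T$ define $F=g$ outside $\mathcal P$. On $\mathcal P$ define $F$ by
$$H_T^{-1}wF=H_T^{-1}w+1,$$
permuting the petals as $g$ does. Then $F=g$ near $\partial\mathcal P\setminus Y$ and on all $Q_j$. The map $F$ is $g$ precomposed with a homeomorphism supported in $\overline{\mathcal P}$. So it is a branched covering of degree $d$, and $F\to g$ uniformly as $T\to\infty$.

Let $\sigma_0$ be the conformal structure pulled back by $H_T^{-1}w$ on $\mathcal P$, and standard elsewhere. It is standard outside $\mathcal P_T=w^{-1}(\mathbb C\setminus T\Pi)$, and in particular on all $Q_j$. Put $\sigma_n=(F^n)^*\sigma_0$. On $\mathcal P$ we have $\sigma_n=\sigma_0$. Hence $\sigma_n$ is eventually constant at almost every point. Call its limit $\sigma_\infty$.

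### Step 2. The nest and its moduli

Let $d_0=\operatorname{dist}(Q_0^0,\partial Q_0)$. By Lemma 3, choose $\delta$ so that $\Omega\cap\mathcal P=\emptyset$ and the components of $\Omega$ have diameter less than both $d_0$ and $\operatorname{dist}(U,\bigcup Q_j)$. Also take $\eta\le d_0/4$.

If a component $X$ of $\Omega$ meets $Q_j^0$, then inductively $g(X),\dots,g^j(X)$ lie in $\Omega$. So $g^j(X)$ misses $\partial Q_0$, and $X\subset Q_j$. By (P), $u$ has bounded oscillation on the components of $\Omega$ near $Y$.

Fix a large $s_0$, assume $T\ge s_0$, and put
$$s_{k+1}=s_k+\ell_k,\qquad\ell_k=\min(s_k,T),\qquad B_k(y)=(\{u>s_k\}\cup\{y\})^*.$$
Then $\{u>s_k\}\subset B_k\setminus Y\subset\{u>s_k-C\}$. So this is a nest, and $B_0$ is independent of $T$.

For $n\ge0$, let $\varphi_n$ denote the principal homeomorphism uniformizing $\sigma_n$. Its existence is shown just after the next lemma. Put $\varphi_n=\mathrm{id}$ for $n<0$.

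**Lemma 7.** There is $\kappa>0$, independent of $T,m,k$, with the following property. If $m\ge0$ and $|\varphi_l-\mathrm{id}|\le\eta$ for all $l<m$, then $\operatorname{mod}_{\sigma_m}(B_k(y),B_{k+1}(y))\ge\kappa$.

*Proof.* Fix a smooth conformal metric on $\mathcal S_1$ that equals $|dw|$ on $\{\operatorname{Re}w\le1\}$, and scale it by $T$ to $\mathcal S_T$. In this metric $\|H_T\|$ is uniformly Lipschitz, and $\{s\le\|H_T\|\le s'\}$ has area at most $C(s'-s)\min(s',T)$. Transport the metric to $\mathcal P$.

On each $Q_j$, $j\ge1$, pull back the Euclidean metric by $\varphi_{m-j}g^j$. This map is $\sigma_m$-conformal; for $j>m$ the reason is that $\sigma_m$ is standard on $Q_j$. In this metric $Q_j$ has bounded area, and paths from $Q_j^0$ to $\partial Q_j$ have length at least $d_0/2$.

Let $\rho$ be the maximum of all these metrics. By (P), a path of $\rho$-length less than $\min(1,d_0/2)$ stays in one petal or in one $Q_j$. So $u$ has bounded oscillation on it.

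Along a path crossing our annulus, $u$ varies by at least $\ell_k-C$. As $s_0$ is large, such a path has length at least $c\ell_k$. The annulus lies in $\{s_k-C\le u\le s_{k+1}\}$, so its area is at most $C\ell_k^2$. The length–area inequality gives the result. ∎

For $m=0$ the hypothesis holds trivially. So the points of $Y$ are punctures for $\sigma_0$, and $\varphi_0$ exists by uniformization. Uniformizing the branched covering $\varphi_{n-1}F$ then gives $\varphi_n$, and $\varphi_{n-1}F\varphi_n^{-1}$ is rational.

Each $\varphi_n$ is locally quasiconformal off a finite set. It is conformal outside a fixed disc $D(0,R)\supset\Omega\cup B_0$, so it maps that disc into $D(0,2R)$.

### Step 3. Induction on $n$

**Claim.** Let $0<\eta'\le\eta$. If $T$ is large, then $|\varphi_n-\mathrm{id}|\le\eta'$ for all $n$, and the maps $\psi_n=\varphi_n^{-1}$ satisfy (1) with common constants.

Let $k_T$ be the largest $k$ with $s_k\le T/4$. Then $k_T\to\infty$ as $T\to\infty$, and $\mathcal P_T\subset B_{k_T}$. By (4), $\sigma_0$ has dilatation at most $C(1+l)$ outside $B_{k_T+l}$.

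Let $K_n$ be the dilatation of $\sigma_n$. If $z$ first enters $\mathcal P$ at a time $j\le n$, then $K_n(z)=K_0(g^jz)$. Otherwise $K_n(z)=1$. The local inverse of $g$ at $Y$ maps $\mathcal P_T$ into $\mathcal P$. So a first entry to $\mathcal P$ at a positive time, at a point of $\mathcal P_T\cap B_k$, comes from $V_k$. Consequently
$$\{K_n>1\}\subset B_{k_T}\cup\Omega^n_{k_T},\qquad\{K_n>C(1+l)\}\subset B_{k_T+l}\cup\Omega^n_{k_T+l}.\tag{8}$$

Assume $|\varphi_l-\mathrm{id}|\le\eta'$ for $l<n$. Lemma 7 then applies to every $m\le n$. For $m=n$, together with the area inequality, it gives $\operatorname{area}\varphi_n(B_k)\le Ce^{-ck}$. Lemma 5, with $\chi_l=\varphi_{n-l}$, gives $\operatorname{area}\varphi_n(\Omega_k^n)\le Ce^{-ck}$. Since $K_{\psi_n}\circ\varphi_n=K_n$, (8) yields
$$\operatorname{area}\{K_{\psi_n}>s\}\le Ce^{-c(k_T+s)}\qquad(s\ge1),\tag{9}$$
with constants independent of $n$ and $T$.

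By (D2), principal maps that are conformal outside $D(0,2R)$ and satisfy (9) tend uniformly to the identity as $k_T\to\infty$. So $|\psi_n-\mathrm{id}|\le\eta'$ once $T$ exceeds a threshold independent of $n$. The same bound holds for the inverse $\varphi_n$. This closes the induction and proves the Claim.

### Step 4. Convergence

Fix such a $T$. By (D2), every subsequence of $(\psi_n)$ has a further subsequence converging uniformly to a principal David map $\psi$. Put $\varphi=\psi^{-1}$. We have
$$\int_{D(0,R)}|D\varphi_n|^2=\int_{\varphi_n(D(0,R))}K_{\psi_n}\le C.$$
Hence $\varphi\in W^{1,2}_{\rm loc}$, and by weak convergence it solves the Beltrami equation of $\sigma_\infty$.

To see that the limit is unique, we use a standard composition estimate (compare [HK]). For a smooth map $\alpha$ and a bounded domain $O$,
$$\int_O|D(\alpha\psi)|\le\Big(\int_{\psi(O)}|D\alpha|^2\Big)^{1/2}\Big(\int_OK_\psi\Big)^{1/2}.$$
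By mollification, $\alpha\psi$ lies in $W^{1,1}_{\rm loc}$ and obeys the chain rule for every continuous $\alpha\in W^{1,2}_{\rm loc}$.

Taking $\alpha=\varphi$ and using (D1) shows that $\psi^*\sigma_\infty$ is standard almost everywhere. Taking $\alpha=\widetilde\varphi$, another subsequential limit, then gives $\bar\partial(\widetilde\varphi\psi)=0$. By Weyl's lemma and the normalization, $\widetilde\varphi=\varphi$.

Thus $\varphi_n\to\varphi$, and
$$f=\varphi F\varphi^{-1}=\lim_{n\to\infty}\varphi_{n-1}F\varphi_n^{-1}$$
is rational of degree $d$. As $T\to\infty$, we have $\varphi\to\mathrm{id}$ and $f\to g$. Lemma 2 gives assertion 1.

If $g$ is a polynomial, its totally invariant point is totally invariant for $F$. So $f$ becomes a polynomial after a Möbius conjugacy close to the identity.

### Step 5. The pinching path

For each petal, the map $\iota(\omega)=\varphi w^{-1}(Th(\omega))$ is conformal on $\mathcal S_1\setminus(2M/T)\Pi$. In these charts $f$ acts by $\omega\mapsto\omega+1/T$. So the points $\iota(+\infty)$ form attracting cycles with nonzero multipliers, and these cycles attract $\varphi(\mathcal P)$.

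The core lines give periodic arcs whose backward ends land on $\varphi(Y)$. By the Snail Lemma [Mi, §16], applied to the local inverse, these points are repelling or parabolic. No $F$-orbit converges to $Y$ without landing on it: such an orbit would enter $\mathcal P$, and would then converge to an attracting cycle. So $\varphi(Y)$ is repelling, which proves assertion 2. The set $\varphi(Y)$ is backward stable, because $F$ and $g$ have the same pullbacks of subsets of $U$.

A critical orbit that enters $\mathcal P$ does so first at a point independent of $T$. For large $T$ this point has $\|w\|<T/4$, and afterwards the orbit moves horizontally in $\mathcal S_T$. Hence the bands $\iota\{|\operatorname{Im}\omega|>\frac14\}$ define a simple pinching path of $f$. The conformal charts $\iota$ satisfy (6), with $\mathbf D=\varphi(\mathcal P_T)$.

Since $\psi^*\sigma_\infty$ is standard, $\psi$ has exactly the coefficient described in Remark 6. By (D1), it is the David map of §5. The limit $\widetilde g$ of the path, in the principal normalization, therefore satisfies $\widetilde g\psi=\psi f=g\psi$ on $J(f)$. Hence $\widetilde g=g$. ∎

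## 7. Proof of Theorem C

Mañé's theorem [Ma] says that sufficiently small discs about a Julia point have uniformly small pullbacks, provided the point is neither parabolic periodic nor in the $\omega$-limit set of a recurrent critical point. Applying it at $Y'$ gives case 1. Case 2 holds because limit continua lie in the Julia set.

For case 3 we use three known theorems.

- **Kiwi** [Ki]. Let a polynomial have connected Julia set $J$ and no irrationally indifferent cycle, and let $y\in J$ have finite orbit. Then the fibre of $y$ is trivial: for each $\xi\in J\setminus\{y\}$ there is a finite set $Z\subset J\setminus\{y,\xi\}$ of points with finite orbit such that $y$ and $\xi$ lie in different components of $J\setminus Z$. Moreover, the only impressions containing $y$ are those of the finitely many rays landing at $y$. These rays are rational, and their impressions equal $\{y\}$.
- **Roesch–Yin** [RY]. A bounded Fatou component of a polynomial that is not eventually a Siegel disc is a Jordan domain.
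- **Plane separation** [W, Chapter VI, §3]. Let $A_1,A_2\subset\mathbb C$ be compact with finite intersection, and let $y\in A_1\setminus A_2$ and $\xi\in A_2\setminus A_1$. Then some Jordan curve separates $y$ from $\xi$ and meets $A_1\cup A_2$ only within $A_1\cap A_2$.

In Kiwi's setting $J\setminus Z$ has finitely many components. Indeed, the angles whose impressions miss $Z$ form finitely many intervals. The union of the impressions over each interval is connected, and these unions cover $J\setminus Z$.

### Step 1. No nondegenerate limit continuum meets $Y$

Suppose a limit continuum $X=\lim\overline{X_k}$ contains $y\in Y$ and $\xi\ne y$. Let $\mathcal K$ be the component of the filled Julia set containing $y$. Then $X\subset\partial\mathcal K$.

An iterate of $f$ has a polynomial-like restriction $O_1\to O_0$, bounded by equipotentials, whose filled Julia set is $\mathcal K$. Its straightening [DH] has connected Julia set and no irrationally indifferent cycle. By Kiwi's theorem and plane separation, there is a Jordan curve $\gamma$ that separates $y$ from $\xi$ and meets $\partial\mathcal K$ in finitely many points, all with finite orbit. The rest of $\gamma$ consists of finitely many open arcs. Each lies in a component $O$ of $\widehat{\mathbb C}\setminus\partial\mathcal K$, and these components are simply connected.

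Call a set $\beta$ *good* if, for some $n_0$, the closure of $\bigcup_{n\ge n_0}f^n(\beta)$ misses $Y'$. Compact subsets of the Fatou set are good by (O). So is any path $\beta$ in the Fatou set that converges to a periodic point and satisfies
$$f^\ell(\beta)\subset\beta\cup(\text{a compact subset of the Fatou set})\tag{10}$$
for some $\ell\ge1$. Lifts of good paths are good.

We claim that each end of each arc of $\gamma$ converges to the same point and the same prime end of $O$ as some good path in the Fatou set. By lifting, it suffices to treat periodic ends.

*Suppose $O$ is bounded.* By Sullivan's theorem we may assume that $O$ and the endpoint $z$ are fixed by $f^\ell$. By [RY], $f^\ell|\overline O$ is conjugate to a Blaschke product. The boundary fixed point corresponding to $z$ is either repelling or the Denjoy–Wolff point. In the first case a backward invariant path converges to it, and in the second a forward invariant path does. Both satisfy (10).

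*Suppose $O$ is unbounded.* By Lindelöf's theorem, the prime end is that of a rational ray of the straightened polynomial. We may assume this ray is periodic. Transport it to a path $\Gamma$ in $\mathcal A=O_0\setminus\mathcal K$ with $f^\ell\Gamma(s+1)=\Gamma(s)$. If the Julia set of $f$ is disconnected, $\Gamma$ may meet it, so we modify $\Gamma$.

Join $\Gamma(0)$ to an escaping point by a path $\alpha$ in $\mathcal A$. Let $\alpha'$ be its lift by $f^\ell$ starting at $\Gamma(1)$. The path $\alpha^{-1}\cdot\Gamma[0,1]\cdot\alpha'$ can be homotoped in $\mathcal A$, with fixed endpoints, into the basin of infinity. This is because its non-escaping points are covered by finitely many disjoint closed discs in $\mathcal A$ bounded by low equipotentials. The successive lifts of the new path join up to a path satisfying (10). It stays at bounded hyperbolic distance from $\Gamma$ in $\mathcal A$, so it has the same endpoint and prime end. This proves the claim.

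Now replace each arc of $\gamma$ by its two good ends, joined by a compact path in $O$ within the Fatou set. Near each endpoint, the old and new paths can be joined in $O$ by arbitrarily short arcs, since they converge to the same prime end. As $O$ is simply connected, the new closed curve $\gamma'$ is homologous to $\gamma$ in $\widehat{\mathbb C}\setminus\{y,\xi\}$. So $\gamma'$ separates $y$ from $\xi$, and it is good.

For large $k$, the pullback $X_k$ therefore meets $\gamma'$. Its order $n_k$ tends to infinity, because $X$ is nondegenerate. Thus $\operatorname{dist}(f^{n_k}(\gamma'),Y')\to0$, which contradicts goodness.

### Step 2. Backward stability

By Step 1 and Lemma 3, $B^*$ shrinks to $y$ when $B$ does. So there is a nest such that each component of $V_{k+1}$ has modulus at least $1$ in the corresponding component of $V_k$.

For fixed $k$, Lemmas 4(b) and 1(a) give $\operatorname{area}W\ge c_k(\operatorname{diam}W)^2$ for all components $W$ of $\Omega_k$. Given $\varepsilon>0$, only finitely many of them have diameter at least $\varepsilon$. Suppose there is one for every $k$. König's lemma then gives nested components $W_k$ of $\Omega_k$, all of diameter at least $\varepsilon$.

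Let $m$ be the entry time of $W_k$. If $f^m(W_{k+1})\subset V_{k+1}$, Lemma 1(b) gives $\operatorname{mod}(W_k,W_{k+1})\ge N^{-2}$.

Otherwise take $z\in W_{k+1}$ and construct $\widetilde X\subset W_k$ as in (3). The set $f^{m+j}(W_{k+1})$ is a pullback of a component of $V_{k+1}$, and it meets $V_0$. By (2) it lies in $V_0\subset D(Y',\delta/2)$. Lemma 1(b) gives
$$\operatorname{mod}(W_k,W_{k+1})\ge\frac{\log2}{2\pi(NN_0)^2}.$$

In both cases the bound is independent of $k$. By Grötzsch's inequality $\operatorname{diam}W_k\to0$, a contradiction.

So for some $k$ all components of $\Omega_k$ have diameter less than $\varepsilon$. Every pullback of a disc $D(y',\delta')\subset V_k$ lies in one of them. Hence $Y$ is backward stable. ∎

The Corollary follows from Theorems A, B and C(3).

## References

- [CJY] L. Carleson, P. Jones, J.-C. Yoccoz, *Julia and John*, Bol. Soc. Brasil. Mat. 25 (1994).
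- [CT] G. Cui, L. Tan, *Hyperbolic-parabolic deformations of rational maps*, arXiv:1501.01385.
- [D] G. David, *Solutions de l'équation de Beltrami avec $\|\mu\|_\infty=1$*, Ann. Acad. Sci. Fenn. 13 (1988).
- [DH] A. Douady, J. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985).
- [GGP1] N. Gao, Y. Gao, W. Peng, *On parabolic Fatou domains*, arXiv:2509.09914.
- [GGP2] N. Gao, Y. Gao, W. Peng, *Rigidity of simple parabolic maps*, arXiv:2608.22328.
- [GM] L. Goldberg, J. Milnor, *Fixed points of polynomial maps II*, Ann. Sci. École Norm. Sup. 26 (1993).
- [H1] P. Haïssinsky, *Chirurgie parabolique*, C. R. Acad. Sci. Paris 327 (1998).
- [H2] P. Haïssinsky, *Déformation J-équivalente de polynômes géométriquement finis*, Fund. Math. 163 (2000).
- [H3] P. Haïssinsky, *Pincements de polynômes*, Comment. Math. Helv. 77 (2002).
- [HK] S. Hencl, P. Koskela, *Lectures on Mappings of Finite Distortion*, Springer, 2014.
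- [HT] P. Haïssinsky, L. Tan, *Convergence of pinching deformations and matings of geometrically finite polynomials*, Fund. Math. 181 (2004).
- [Ka] T. Kawahira, *Semiconjugacies between the Julia sets of geometrically finite rational maps*, Ergodic Theory Dynam. Systems 23 (2003).
- [Ki] J. Kiwi, *Real laminations and the topological dynamics of complex polynomials*, Adv. Math. 184 (2004).
- [Ma] R. Mañé, *On a theorem of Fatou*, Bol. Soc. Brasil. Mat. 24 (1993).
- [Mi] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton, 2006.
- [PR] F. Przytycki, J. Rivera-Letelier, *Statistical properties of topological Collet–Eckmann maps*, Ann. Sci. École Norm. Sup. 40 (2007).
- [R] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems 27 (2007).
- [RY] P. Roesch, Y. Yin, *Bounded critical Fatou components are Jordan domains for polynomials*, Sci. China Math. 65 (2022).
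- [T] P. Tukia, *Compactness properties of $\mu$-homeomorphisms*, Ann. Acad. Sci. Fenn. 16 (1991).
- [W] G. Whyburn, *Analytic Topology*, Amer. Math. Soc., 1942.
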